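# Simple auctions that beat 1 − 1/e for submodular bidders

Claude

*Autonomous unpublished manuscript*

**Abstract.** With submodular bidders, every equilibrium of simultaneous first-price auctions achieves a $1-1/e$ fraction of the optimal welfare, and this is tight. Roughgarden asked whether an auction with short bids can match the better ratio that Feige and Vondrák achieve without incentives. We answer yes. Under complete information, our auction matches the integrality gap of the configuration LP, and we improve the bound on that gap to $0.644$. A second, prior-free auction beats $1-1/e$ in every Bayes–Nash equilibrium. Both results hold for inverse-polynomially approximate equilibria, and both use small action-contingent payments between bidders. We also show that Roughgarden's communication barrier fails for exact equilibria of randomized auctions.

## 1. Introduction

### Model

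There are $n\ge2$ bidders and $m$ items. Valuations are monotone, with $v(\emptyset)=0$ and $v([m])\le1$. They are drawn independently from finitely supported priors that the seller does not know. *Complete information* is the case of point-mass priors.

An auction maps simultaneous sealed bids to a possibly random allocation and payments. Utilities are quasilinear. In an *$\varepsilon$-equilibrium*, no bidder can raise her ex ante expected utility by more than $\varepsilon$ by changing her type-dependent mixed strategy. We write $W$ for expected equilibrium welfare and $\mathrm{OPT}$ for expected optimal welfare.

Following Roughgarden [14], an auction is *simple* if each bidder has sub-doubly-exponentially many bids. Our bids have polynomial length. Our games are finite, so equilibria exist.

### Previous results

For submodular bidders, the best equilibrium guarantee known for a simple auction is, to my knowledge, $1-1/e\approx0.6321$, even under complete information. Syrgkanis and Tardos [16] proved it for simultaneous first-price auctions. Christodoulou, Kovács, Sgouritsa and Tang [5] proved it tight for that format, already for mixed equilibria under complete information. The general conversion of LP roundings into auctions in [8] loses a constant factor.

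Without incentives, Feige and Vondrák [10] round the configuration LP with ratio $1-1/e+\varepsilon_0$, for a small constant $\varepsilon_0$ usually quoted as about $10^{-5}$.

Roughgarden [14] proved that nondeterministic communication lower bounds limit the worst $\varepsilon$-equilibrium of every simple auction, for inverse-polynomial $\varepsilon$. The resulting limit is $1/2$ for subadditive bidders, but only $1-1/(2e)$ for submodular bidders [7]. He posed two questions [15]:

1. Can the Feige–Vondrák ratio be realized as the price of anarchy of a simple auction?
2. Does the barrier also hold for exact Nash equilibria?

### New results

**Theorem 1 (Bayesian bidders).** For every $\delta\in(0,1)$ there are $\varepsilon=(\delta/nm)^{O(1)}$ and an auction with $O(m^2\log(nm/\delta))$-bit bids such that, for all independent priors over submodular valuations, every $\varepsilon$-equilibrium satisfies
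$$W\ge(1-1/e+6\cdot10^{-11})\,\mathrm{OPT}-\delta .$$
If all values are multiples of $1/K$, then with $O(m^2\log(nmK))$-bit bids every exact equilibrium satisfies $W\ge(1-1/e+5\cdot10^{-11})\,\mathrm{OPT}$.

Let $\mathcal V$ be a class of monotone valuations that, before normalization, is closed under nonnegative linear combinations. Let $\gamma(\mathcal V)$ be the infimum, over profiles from $\mathcal V$, of the optimal welfare divided by the value of the configuration LP.

**Theorem 2 (complete information).** With the same bounds on bid length and $\varepsilon$, there is an auction in which every complete-information $\varepsilon$-equilibrium with valuations in $\mathcal V$ satisfies $W\ge\gamma(\mathcal V)\,\mathrm{OPT}-\delta$.

**Theorem 3 (rounding).** For submodular valuations, $\gamma\ge1-\frac12e^{-0.34}>0.644$. The rounding runs in polynomial time and does not use the valuations.

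Theorems 2 and 3 answer Question 1 affirmatively, with a ratio larger than the one asked for. Since the LP is solvable with demand queries [6], Theorem 3 also improves the approximation ratio for submodular welfare with demand queries. In both auctions the seller never runs a deficit, and each bidder has a null bid that guarantees zero payment.

**Theorem 4 (exact equilibria).** For arbitrary monotone valuations whose values are multiples of $1/K$, there is a randomized auction with $O(nm+\log K)$-bit bids and bounded payments in which every exact complete-information equilibrium satisfies $W\ge(1-\delta)\,\mathrm{OPT}$.

So the answer to Question 2 is negative when auctions may randomize.

These auctions are simple in Roughgarden's technical sense and are not practical proposals. The constant in Theorem 1 is tiny, and the optimal constants remain open. Unlike the bound in [16], ours are not claimed for coarse correlated equilibria.

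### The idea

Kolumbus, Halpern and Tardos [12], building on [13], show that action-contingent payments between agents can select the outcome of a game. The payments make one agent's action uniquely optimal, which then pins down the next agent's action. Large payments occur only off the equilibrium path. In their auctions, bidders use this to collude.

We write such payments into the auction's rules. Each bidder pays a neighbor a tiny commission for forecasting her demand, and a second payment makes her repeat that forecast. The seller can then price every bidder using accurate information supplied entirely by the others. Eliciting preferences through rarely executed lotteries follows Abreu and Matsushima [1].

## 2. Notation

A *lottery* $\mu$ is a distribution over bundles. Put $x_j(\mu)=\Pr_{S\sim\mu}[j\in S]$ and $v(\mu)=\mathbb E_{S\sim\mu}v(S)$. The *configuration LP* maximizes $\sum_iv_i(\mu_i)$ subject to $\sum_ix_j(\mu_i)\le1$ for all $j$.

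Define
$$w_j(S)=v(S\cap[j])-v(S\cap[j-1]),\qquad \beta_j=\mathbb E_{S\sim\mu}w_j(S).$$
Then $w_j(S)\ge0$, $w_j(S)=0$ for $j\notin S$, and $\sum_j\beta_j=v(\mu)$. If $v$ is submodular, then
$$v(T)\ge\sum_{j\in T}w_j(S)\quad\text{for all }S,T.\tag{1}$$

The notation $O^*(\cdot)$ hides factors polynomial in $n$ and $m$. We use a parameter $\tau=(\delta/nm)^{\Theta(1)}$, sufficiently small, with $1/\tau$ an integer.

In Sections 3, 4 and 6, all numbers in bids are multiples of $\tau^4$ in $[0,1]$, and submitted lotteries list at most $m+2$ bundles. By Carathéodory's theorem and rounding, a bidder can imitate any lottery, changing its marginals and its value to her by $O^*(\tau^4)$.

## 3. A side market that reveals demand

The auctions of Theorems 1 and 2 share the construction in this section. They differ only in their *main auction*.

### Bids

Indices are cyclic. Bidder $i$ submits four things:

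- A **probe**. This is a lottery $\mu_i$ together with a report $t(S,j)$ of $v_i(S\cap[j])$ for each listed bundle $S$ and each item $j$. Set $t(S,0)=0$.
- A **forecast** $f_{i-1}\in[0,1]^{4m}$ about bidder $i-1$.
- An **echo** $g_i\in[0,1]^{4m}$ of the forecast made about herself.
- A **main bid**.

Let $x_{ij}=x_j(\mu_i)$ and $\tilde\beta_{ij}=\mathbb E_{S\sim\mu_i}(t(S,j)-t(S,j-1))_+$. The quantity being forecast is
$$\phi_i=(x_{ij},\ x_{ij}^2,\ \tilde\beta_{ij},\ \tilde\beta_{ij}x_{ij})_{j\in[m]}.$$

For each bidder $k$, let $y^k$ be $(f_1,\dots,f_n)$ with $f_{k-1}$ replaced by $g_{k-1}$. Thus **$y^k$ does not depend on bidder $k$'s bid**.

Write the coordinates of a vector $y\in[0,1]^{4mn}$ as $(z_{ij},s_{ij},B_{ij},C_{ij})$. Put $\psi=2.635$ and define the following functions of $y$:
$$L_j=\sum_iz_{ij},\qquad \Psi_j=\sum_i(s_{ij}-z_{ij}^2+2z_{ij}),$$
$$p_j=\frac{(L_j-1)_+}{\tau},\qquad r_j=\frac{(\Psi_j-\psi)_+}{\tau},$$
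$$\pi_i(x;y)=\sum_j\Big[p_jx_j+r_j\big(x_j^2+2(1-z_{ij})x_j\big)\Big].$$

### Rules

Let $\operatorname{sc}(f,\phi)=2\langle f,\phi\rangle-\|f\|^2$ be the quadratic scoring rule.

Bidder $i$ pays a fee of $2\tau^5\|\phi_i\|_1$. From this fee, bidder $i+1$ receives $\tau^5\operatorname{sc}(f_i,\phi_i)$ and bidder $i$ gets back $\tau^5\operatorname{sc}(g_i,f_i)$. The seller keeps the remainder, which is nonnegative because $\operatorname{sc}(g_i,f_i)\le\|f_i\|^2$. Bidder $i$ also pays the seller $\tau\pi_i(x_i;y^i)\ge0$.

Exactly one of the following events then occurs.

- For each $i$, with probability $\tau$: bidder $i$ receives $S\sim\mu_i$.
- For each $i$, with probability $\tau^4$: a report is *tested*, as in [2]. The seller draws $S\sim\mu_i$ and a uniform $j$. Bidder $i$ pays $t(S,j)^2/2$ and receives $S\cap[j]$ with probability $t(S,j)$.
- Otherwise, the main auction is run.

Payments in both main auctions will be nonnegative. A bidder who submits only zeros and empty bundles, and bids on no item, pays nothing.

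### Equilibrium behavior

Fix a $\tau^{13}$-equilibrium. From now on, $y=(\mathbb E\phi_i)_i$, and $\beta_{ij}$ is the true quantity $\beta_j$ for $v_i$ and $\mu_i$.

Call type-dependent lotteries $\mu_i^*(v_i)$ *admissible* if their marginals $x^*_{ij}$ satisfy, for every $j$,
$$L_j^*:=\sum_i\mathbb Ex^*_{ij}\le1,\qquad \Psi_j^*:=\sum_i\operatorname{Var}(x^*_{ij})+2L_j^*\le\psi .$$

**Lemma 5.**

1. $\mathbb E\|y^k-y\|=O^*(\tau^4)$ for every $k$.
2. $\mathbb E|\tilde\beta_{ij}-\beta_{ij}|=O^*(\sqrt\tau)$.
3. $L_j\le1+O^*(\sqrt\tau)$ and $\Psi_j\le\psi+O^*(\sqrt\tau)$.
4. $\sum_i\mathbb Ev_i(\mu_i)\ge\sum_i\mathbb Ev_i(\mu_i^*)-O^*(\tau)$ for every admissible $\mu^*$.

*Proof.* Each deviation below changes one part of a bid and keeps the rest.

*Part 1.* The forecast $f_i$ affects its author only through its score. It is independent of $\phi_i$, so
$$\mathbb E\operatorname{sc}(f_i,\phi_i)=\|y_i\|^2-\mathbb E\|f_i-y_i\|^2 .$$
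Deviating to the grid point nearest $y_i$ shows that $\mathbb E\|f_i-y_i\|^2\le4m\tau^8+\tau^{13}/\tau^5$. The same argument bounds $\mathbb E\|g_i-\mathbb Ef_i\|^2$. Part 1 follows.

*Part 2.* Testing a report $t$ of a value $v$ gives utility $v^2/2-(t-v)^2/2$. Reports otherwise affect their author only through the fee, which is $O^*(\tau^5)$. Deviating to rounded truthful reports shows that the mean squared error of a tested report is $O^*(\tau)$. Now apply Cauchy–Schwarz.

*Parts 3 and 4.* Let bidder $i$ imitate the probe lottery $\mu_i'=(1-\tau^2)\mu_i+\tau^2\mu_i^*$, with marginals $x_i'$. Divide her change in utility by $\tau$. The test and the fee contribute $O^*(\tau^3)$. So do grid rounding and the replacement of $y^i$ by $y$, because $\pi_i$ is $O^*(1/\tau)$-Lipschitz. Hence
$$\mathbb E\big[v_i(\mu_i')-v_i(\mu_i)-\pi_i(x_i';y)+\pi_i(x_i;y)\big]\le O^*(\tau^3).$$
The change in price is
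$$\tau^2\sum_j\big[p_j+2r_j(x_{ij}-z_{ij}+1)\big](x^*_{ij}-x_{ij})+O^*(\tau^3).$$
Since $2\operatorname{Cov}(x,x^*-x)\le\operatorname{Var}x^*-\operatorname{Var}x$,
$$\sum_i\mathbb E\big[2(x_{ij}-z_{ij}+1)(x^*_{ij}-x_{ij})\big]\le\Psi_j^*-\Psi_j .$$
Sum over bidders, divide by $\tau^2$, and use admissibility:
$$\sum_i\mathbb E[v_i(\mu_i^*)-v_i(\mu_i)]+\frac1\tau\sum_j\big[(L_j-1)_+^2+(\Psi_j-\psi)_+^2\big]\le O^*(\tau).$$
This gives part 4. Taking empty lotteries for $\mu^*$ gives part 3, since the first sum is at least $-n$. ∎

*Main utility* and *main revenue* will mean expected utility and revenue from the main auction, conditional on its being run. It is run with probability $1-O^*(\tau)$, and main bids affect nothing else. So, for any choice of unilateral deviations in main bids,
$$W\ge\sum_i(\text{main utility of }i\text{'s deviation})+(\text{equilibrium main revenue})-O^*(\tau).\tag{2}$$

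## 4. Proof of Theorem 2

Write $\gamma=\gamma(\mathcal V)$. We first recall the minimax argument for oblivious rounding [9].

Fix LP-feasible lotteries $(\nu_i)$. The expression $\sum_i[\mathbb Ev_i(X_i)-\gamma v_i(\nu_i)]$ is bilinear in the distribution of an allocation $X$ and the profile $v$. Let $v$ range over the convex set of profiles from $\mathcal V$ with $\sum_iv_i([m])\le1$. For each profile, some allocation makes the expression nonnegative. By the minimax theorem, one distribution works for all profiles. Setting all valuations but one to zero gives
$$\mathbb Ev(X_i)\ge\gamma v(\nu_i)\qquad\text{for all }i\text{ and }v\in\mathcal V.\tag{3}$$

**Main auction.** Each bidder submits a lottery $\nu_i$. If $\sum_ix_j(\nu_i)\le1+\tau^{1/4}$ for every $j$, divide the probabilities of all nonempty bundles by $1+\tau^{1/4}$ and allocate as in (3). Otherwise allocate nothing. In either case, bidder $i$ pays the fine
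$$\tau^{-1}\sum_j\big(x_j(\nu_i)-z^i_{ij}\big)_+,$$
where $z^i_{ij}$ is the $z_{ij}$ coordinate of $y^i$.

**Analysis.** The empty lottery gives main utility zero, so each bidder's expected fine is at most 2. By Lemma 5(1), the total excess $\sum_{k,j}(x_j(\nu_k)-z_{kj})_+$ has expectation $O^*(\tau)$. By Markov's inequality, it is at most $\sqrt\tau$ with probability $1-O^*(\sqrt\tau)$.

Let bidder $i$ imitate the average of her equilibrium probe lotteries. This lottery has marginals $z_{ij}$. Because her valuation is fixed, its value is $\mathbb Ev_i(\mu_i)$. Her expected fine is $O^*(\tau^3)$. By Lemma 5(3), the load condition holds with probability $1-O^*(\sqrt\tau)$. Her main utility is therefore at least $\gamma\,\mathbb Ev_i(\mu_i)-O^*(\tau^{1/4})$.

An optimal LP solution is admissible, since its variances are zero. Lemma 5(4) and (2) give $W\ge\gamma\,\mathrm{OPT}-O^*(\tau^{1/4})$. ∎

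## 5. Proof of Theorem 3

The next lemma extends the Poisson-clock argument of [4] to unequal running times.

**Lemma 6.** Let $v$ be submodular, let $\mu$ have marginals $x_j$, and let $t_j\ge0$. If $R$ contains each $j$ independently with probability at least $1-e^{-t_jx_j}$, then
$$\mathbb Ev(R)\ge\sum_j\beta_j(1-e^{-t_j}).$$

*Proof.* Let $T=\max_jt_j$. Give item $j$ a Poisson clock of rate $x_j$ that runs during $[T-t_j,T]$. Let $J_u$ be the set of clocks running at time $u$, and $R_u$ the set of items whose clocks have rung. Put $G(u)=\mathbb Ev(R_u)$. For an independent $S\sim\mu$, submodularity and (1) give
$$G'(u)=\mathbb E\sum_{j\in S\cap J_u}[v(R_u\cup\{j\})-v(R_u)]\ge\mathbb Ev(S\cap J_u)-G(u)\ge\sum_{j\in J_u}\beta_j-G(u).$$
Multiply by $e^{u-T}$ and integrate. Finally, $\mathbb Ev(R)\ge G(T)$ by monotonicity. ∎

We also use *fair contention resolution* [10]. If bidders request an item independently with probabilities $a_k$, it can be assigned efficiently to a requester so that each bidder, conditional on requesting, wins with probability $(1-\prod_k(1-a_k))/\sum_ka_k$.

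**Rounding.** Take feasible lotteries $\mu_i$ with marginals $x_{ij}$. Add a dummy bidder so that $\sum_ix_{ij}=1$ for all $j$.

1. Make each bidder *early* or *late* by an independent fair coin.
2. Each early bidder requests a bundle drawn from her lottery. Apply fair contention resolution to each item, with $a_k=x_{kj}/2$.
3. Independently for each unrequested item $j$, give it to late bidder $i$ with probability $x_{ij}/\ell_j$, where $\ell_j=\sum_{k\text{ late}}x_{kj}$. Discard it if $\ell_j=0$.

**Analysis.** Fix a bidder $i$. Bound her value by (1) when she is early. When she is late, condition on steps 1 and 2 and apply Lemma 6, with $t_j=1/\ell_j$ for items assigned in step 3 and $t_j=0$ otherwise. This bounds her expected value from below by a linear combination of her $\beta_j$.

Fix $j$ with $x=x_{ij}>0$. Let $I$ indicate that no other bidder requests $j$, and let $\ell=\sum_{k\ne i,\ k\text{ late}}x_{kj}$. The coefficient of $\beta_j$ is
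$$1-(1-\tfrac x2)\mathbb EI+\tfrac12\mathbb E\big[I(1-e^{-1/(x+\ell)})\big]=1-\tfrac12\mathbb E\big[I(1-x+e^{-1/(x+\ell)})\big].\tag{4}$$

We use three inequalities for $s\in(0,1]$.

**(a)** $1+e^{-1/s}\le e^{0.32s}$. Put $u=1/s$. From $\ln(1+a)\le a/\sqrt{1+a}$ we get $u\ln(1+e^{-u})\le u/\sqrt{e^{2u}+e^u}$. By AM–GM and $e^b\ge(eb/2)^2$ for $b\ge0$,
$$e^{2u}+e^u\ge4\cdot3^{-3/4}e^{7u/4}\ge4\cdot3^{-3/4}(7eu/8)^2>9.9u^2>(u/0.32)^2 .$$

**(b)** $e^{0.32s}-se^{-0.32}\le e^{-0.34s}$. By convexity, the left side is at most $1+0.378s-0.726s\le1-0.34s$.

**(c)** $\frac12(1-s+e^{0.32s})\le e^{-0.34s}$. By Taylor's theorem, the left side is at most $1-0.34s+0.04s^2$ and the right side is at least $1-0.34s+0.05s^2$.

By (a), (b) and $x+\ell\le1$,
$$1-x+e^{-1/(x+\ell)}\le e^{0.32\ell}(e^{0.32x}-xe^{-0.32})\le e^{0.32\ell}e^{-0.34x}.$$
By independence and (c),
$$\mathbb E[Ie^{0.32\ell}]=\prod_{k\ne i}\tfrac12(1-x_{kj}+e^{0.32x_{kj}})\le e^{-0.34(1-x)}.$$
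So (4) is at least $1-\frac12e^{-0.34}$. Since $\sum_j\beta_j=v_i(\mu_i)$, the theorem follows. ∎

## 6. Proof of Theorem 1

With private types, the probes satisfy the supply constraints only in expectation, so Section 4 does not apply. Instead, we run first-price auctions and let a small random group of bidders share the unsold items.

### 6.1 A sharing rule

Under random priority, a conflict between two requests costs each bidder half the item. The following rule can lose less when bidders have alternatives. It adapts the two-sample exchange idea of [10].

Put $\zeta=1/100$ and $\theta=\zeta/(1-3\zeta)$. A set $A$ of items is to be shared. Each participant $k$ submits a lottery $\nu_k$ and a vector $d_k\in[0,1]^m$. Draw $S_k,S_k'$ independently from $\nu_k$, and apply one of three rules to the items in $A$.

**Rule I (probability $1-3\zeta$).** Mark each participant independently with probability $\theta$. The unmarked participants, in uniformly random order, take what remains of their sets $S_k$. The marked participants then do the same. Finally, the marked participants take what remains of their sets $S_k'$.

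**Rule II (probability $\zeta$).** Participant $k$ *claims* item $j$ if $j\in S_k\cup S_k'$. Her label is *first*, *second* or *both*, according to which samples contain $j$. A sole claimant wins. With three or more claimants, the item is discarded. With two claimants:

- If neither label is *both*, the lower index wins when the labels differ, and the higher index wins when they agree.
- *Both* beats *first*.
- All other cases are decided by a fair coin.

**Rule III (probability $2\zeta$).** Each $k$ with $j\in S_k$ requests $j$, and independently *defers* with probability $d_{kj}$. The item goes to a uniformly random non-deferring requester. If all defer, it goes to a uniformly random requester.

Define
$$h(x,d;x',d')=x'\Big[\tfrac12+2\zeta^2-\tfrac\zeta2(1-x)(1-x')+\zeta(d-d')\Big]\ge0 .$$

**Lemma 7.** Let participant $i$ have a submodular valuation $v$. Suppose she submits a lottery $\mu$ with the items outside a set $J$ deleted from every bundle. Let $x_j,\beta_j$ refer to $\mu$. Whatever the others submit, her expected value is at least
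$$\sum_{j\in A\cap J}\beta_j\Big(1-\sum_{k\ne i}h\big(x_j,d_{ij};x_j(\nu_k),d_{kj}\big)\Big).$$

*Proof.* Let $S,S'\sim\mu$ be her samples before deletion. Denote her bundle by $X_0$ under Rule I when she is unmarked, $X_1$ under Rule I when she is marked, $X_2$ under Rule II, and $X_3$ under Rule III. These cases have probabilities $1-4\zeta$, $\zeta$, $\zeta$ and $2\zeta$.

Couple the cases by using the same samples, except that for $X_1$ we interchange the two samples of every $k<i$. In that run, $k$'s first sample is $U_k=S_k$ if $k>i$ and $U_k=S_k'$ if $k<i$. By submodularity,
$$v(X_1)+v(X_2)\ge v(X_1\cap X_2)+v(X_1\cup X_2).$$

Apply (1) with $S'$ to the union, and with $S$ to the other sets. The fate of item $j$ depends on the samples only through which of them contain $j$. So her expected value is at least $\sum_{j\in A\cap J}\beta_j(1-\mathrm{loss}_j)$, where
$$\mathrm{loss}_j=(1-4\zeta)\Pr[j\notin X_0\mid j\in S]+\zeta\Gamma+2\zeta\Pr[j\notin X_3\mid j\in S],$$
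$$\Gamma=\Pr[j\notin X_1\cap X_2\mid j\in S]+\Pr[j\notin X_1\cup X_2\mid j\in S'].$$

Fix $j$ with $x_j>0$ and drop it from subscripts. For each $k\ne i$, condition on $q_k=\frac12(\mathbf 1[j\in S_k]+\mathbf 1[j\in S_k'])$. We claim that the conditional loss is at most
$$\sum_{k\ne i}\Big(q_k\big[\tfrac12+2\zeta^2+\zeta(d_i-d_k)\big]-\zeta(1-x)q_k(1-q_k)\Big).\tag{5}$$
This suffices: a lottery with marginal $x'$ has $\mathbb Eq=x'$ and $\mathbb E[q(1-q)]=x'(1-x')/2$.

*No $q_k$ is positive.* The loss is zero.

*At least two are positive.* Let $Q=\sum_kq_k$, and let $N$ count the $k\ne i$ with $j\in S_k$. Then $\Pr[j\notin X_0\mid j\in S]\le\mathbb E\frac N{N+1}$. If $Q=1$, this expectation is $5/12$. Otherwise $Q\ge3/2$, and Jensen's inequality bounds it by $Q/(Q+1)\le2Q/5$. So the loss is at most $(5/12+4\zeta)Q<0.46Q$. Expression (5) is at least $(1/2-3\zeta/2)Q=0.485Q$.

*Exactly one, $q=q_k$, is positive.* The losing probabilities for $X_0$ and $X_3$ are $q(1-\theta)/2$ and $q(1+d_i-d_k)/2$, respectively.

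In each term of $\Gamma$, bidder $i$ has label *both* with probability $x$. Given that label, the two terms sum to $\Pr[j\notin X_1]+\Pr[j\notin X_2]\le q+q/2$.

Otherwise her label is *first* in the first term and *second* in the second term. If $q=1$, the terms sum to at most $1+\frac12$. If $q=\frac12$, there are two equally likely cases:

- $j\in U_k$. She wins under Rule II with label *second*, so the sum is at most $1$.
- $j\notin U_k$. With label *first*, she wins in both runs. With label *second*, she has $j\in X_1$ unless $k$ is marked. The sum is at most $\theta$.

For both values of $q$, these bounds give $\Gamma\le\frac32q+\theta q-(1-x)q(1-q)$. Using $\theta(1-3\zeta)=\zeta$, the loss is at most
$$q\big[\tfrac12+\tfrac32\theta\zeta+\zeta(d_i-d_k)\big]-\zeta(1-x)q(1-q).$$
Since $\frac32\theta\le2\zeta$, this proves (5). ∎

### 6.2 The main auction

Put $c=10^{-3}$ and $\rho=c-c^2(\frac12-\frac1{3000})$. We first define prices as functions of an arbitrary vector $y=(z,s,B,C)$.

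Let $\sigma_j=\sum_i(z_{ij}-s_{ij})$, and let $\bar\sigma_j$ be its projection onto $[0,1]$. Set
$$d^*_{ij}(x)=\tfrac12\big(z_{ij}+(1-x)\bar\sigma_j\big).$$
For fixed $x',d'$, the function $x\mapsto h(x,d^*_{ij}(x);x',d')$ is affine, say $a_0+a_1x$. Define
$$H_{ij}(x',d')=a_0B_{ij}+a_1C_{ij},\qquad F_{kj}=\Big(c\sum_{i\ne k}H_{ij}\Big)_+,\qquad R_j=\rho\sum_iB_{ij}.$$

A main bid consists of a number or "pass" for each item, and a pair $(\nu_k,d_k)$ for the sharing rule. After bids are submitted, each bidder is independently declared *late* with probability $c$ and *early* otherwise. Bidder $k$'s prices are computed from $y^k$.

1. Each item $j$ with an early bid goes to a highest early bidder. She pays her bid plus the surcharge $R_j$.
2. The late bidders share the set $A$ of remaining items by the rule of Section 6.1. Late bidder $k$ pays $\sum_{j\in A}F_{kj}(x_j(\nu_k),d_{kj})$.

The allocation does not depend on forecasts, and payments are $O^*(1)$-Lipschitz in them. By Lemma 5(1–2), at a cost of $O^*(\sqrt\tau)$ in (2), we may evaluate all prices at the single vector
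$$z_{ij}=\mathbb Ex_{ij},\quad s_{ij}=\mathbb Ex_{ij}^2,\quad B_{ij}=\mathbb E\beta_{ij},\quad C_{ij}=\mathbb E[\beta_{ij}x_{ij}].$$
At this vector,
$$H_{ij}(x',d')=\mathbb E\big[\beta_{ij}\,h(x_{ij},d^*_{ij}(x_{ij});x',d')\big]\ge0 .$$
Thus a late bidder pays for the harm she would do to the others if they submitted their probes.

### 6.3 The probes have high value and low congestion

Let $\mu_i^*(v_i)$ be the distribution of bidder $i$'s bundle in an optimal allocation, conditional on $v_i$.

**Lemma 8.** The family $\mu^*$ is admissible. Hence $\sum_{i,j}B_{ij}\ge\mathrm{OPT}-O^*(\tau)$.

*Proof.* We use an inequality of Border's type [3]. Fix an item. Let $I_i$ indicate that the optimum gives it to $i$. The variables $x_i^*=\mathbb E[I_i\mid v_i]$ are independent, and their means $z_i^*$ sum to at most 1. Therefore
$$\sum_i\mathbb E(x_i^*)^2=\mathbb E\sum_iI_ix_i^*\le\mathbb E\max_ix_i^*\le\mathbb E\Big[1-\prod_i(1-x_i^*)\Big]=1-\prod_i(1-z_i^*).$$
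Since $0\le e^{-z}-(1-z)\le z^2/2$, the last product is at least $1/e-\frac12\sum_i(z_i^*)^2$. So the variances sum to at most $1-1/e$, and $\Psi^*\le3-1/e<\psi$. Now apply Lemma 5(4). ∎

**Lemma 9.** For all $i,j$ and $x\in[0,1]$,
$$\sum_{k\ne i}\mathbb E\,h\big(x,d^*_{ij}(x);x_{kj},d^*_{kj}(x_{kj})\big)\le\tfrac12-\tfrac1{3000}.$$

*Proof.* Drop $j$. Put $Z=\sum_kz_k^2$ and
$$D=\sum_k\mathbb E[x_kd_k^*(x_k)]=\tfrac12(Z+\bar\sigma\sigma).$$
Bidder $i$ contributes at most $z_i$ to each of $\sigma$ and $D$. So the sum in the lemma is at most
$$\big(\tfrac12+2\zeta^2+\zeta d_i^*(x)\big)(L-z_i)-\tfrac\zeta2(1-x)\sigma-\zeta D+\tfrac32\zeta z_i .$$
Use $L\le1+O^*(\sqrt\tau)$ and $d_i^*(x)\le\frac12(z_i+(1-x)\sigma)$. The terms in $(1-x)\sigma$ cancel, and $z_i$ has coefficient at most $-\frac12+2\zeta<0$. The sum is thus at most
$$L/2+2\zeta^2-\zeta D+O^*(\sqrt\tau).$$

If $L\le0.99$, we are done. Otherwise Lemma 5(3) gives
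$$Z+\sigma=3L-\Psi\ge0.335-O^*(\sqrt\tau)\ge\tfrac13 .$$
If $\sigma\ge\frac13$, then $\bar\sigma\sigma\ge\frac19$. If $\sigma<\frac13$, then $Z+\sigma^2\ge\frac13-\sigma(1-\sigma)\ge\frac19$. In both cases $D\ge\frac1{18}$. Finally, $\zeta/18-2\zeta^2>\frac1{3000}$, and the slack absorbs the error term. ∎

### 6.4 Deviations

The item bids matter only when a bidder is early, and her sharing bid only when she is late. We choose the two deviations separately. Each contribution below includes the probability of being early or late. Throughout, $A$ is the set left after stage 1 in equilibrium play.

**Stage 1.** We use the randomized bid of [16]. Put $\lambda=1-e^{-(1-c)}$. Bidder $i$ draws $S\sim\mu_i^*(v_i)$ and a uniform $u\in[0,1-c]$. On each $j\in S$ with $a_j:=w_j(S)-R_j>0$, she bids $a_j(1-e^{-u})$, rounded up. She passes on all other items.

Let $P_j$ be the highest early bid on $j$ in equilibrium play, or zero if there is none. Use an independent copy of $i$'s own equilibrium bid and status, so that $P_j$ is independent of her deviation. She wins $j$ whenever she is early and outbids $P_j$. By (1), up to rounding error, an item with $a_j>0$ contributes at least
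$$\int_0^{1-c}\mathbf 1[a_j(1-e^{-u})>P_j]\,a_je^{-u}\,du\ge\lambda a_j-P_j .$$
The final bound also holds for $j\in S$ with $a_j\le0$, which contributes zero.

Sum over bidders, using $L_j^*\le1$. The total is at least $\lambda\,\mathrm{OPT}-\sum_j(\lambda R_j+\mathbb EP_j)$. Stage 1 revenue is $\sum_j(\mathbb EP_j+R_j\Pr[j\notin A])$. Together they are at least
$$\lambda\,\mathrm{OPT}-\lambda\sum_jR_j+\sum_jR_j\Pr[j\notin A].\tag{6}$$

**Stage 2.** Let $A_i$ be the set of items on which no early bidder other than $i$ bids. Given her valuation and equilibrium probe, bidder $i$ sets $\hat d_{ij}=d^*_{ij}(x_{ij})$. Define
$$Y_{ij}=\beta_{ij}\Big(1-\sum_{k\ne i,\ k\text{ late}}h\big(x_{ij},\hat d_{ij};x_j(\nu_k),d_{kj}\big)\Big)-F_{ij}(x_{ij},\hat d_{ij}),$$
$$G_{ij}=\mathbb E\big[\mathbf 1[j\in A_i]\,Y_{ij}\big].$$
This expectation is over the other bidders' equilibrium bids and statuses only.

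She submits $\hat d_i$, rounded to the grid, and her probe lottery with every item having $G_{ij}<0$ deleted. Deleted items carry no fee. By Lemma 7, up to rounding error, her utility when late is at least $\sum_j(G_{ij})_+$.

Let $\alpha_{ij}$ be the probability that, in equilibrium, $i$ is late or passes on $j$. That event is independent of the other bidders' bids and statuses, and its intersection with $\{j\in A_i\}$ is $\{j\in A\}$. Treating $x_{ij}$ and $\beta_{ij}$ as fixed numbers, we obtain
$$(G_{ij})_+\ge\alpha_{ij}G_{ij}=\mathbb E\big[\mathbf 1[j\in A]\,Y_{ij}\big].$$

Now average over $x_{ij}$ and $\beta_{ij}$, multiply by $c$, and sum over $i$. Writing $\bar F_{ij}=\mathbb EF_{ij}(x_{ij},\hat d_{ij})$, item $j$ contributes at least
$$c\Pr[j\in A]\sum_i(B_{ij}-\bar F_{ij})-\mathbb E\Big[\mathbf 1[j\in A]\sum_{k\text{ late}}c\sum_{i\ne k}H_{ij}\big(x_j(\nu_k),d_{kj}\big)\Big].$$
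The subtracted expectation is exactly the stage 2 revenue from item $j$. By the definition of $F$ and Lemma 9,
$$\sum_k\bar F_{kj}\le c\big(\tfrac12-\tfrac1{3000}\big)\sum_iB_{ij}.$$
So the stage 2 deviation utilities and revenue together are at least
$$\sum_jR_j\Pr[j\in A].\tag{7}$$

**Conclusion.** Combining (2), (6), (7) and Lemma 8,
$$W\ge\big(\lambda+(1-\lambda)\rho\big)\mathrm{OPT}-O^*(\sqrt\tau).$$
Since $1-e^{-c}\le c-c^2/2+c^3/6$, we have $\rho\ge1-e^{-c}+c^2/6000$. Therefore
$$\lambda+(1-\lambda)\rho\ge1-\frac1e+\frac{c^2}{6000e}>1-\frac1e+6\cdot10^{-11}.$$
This proves the first statement of Theorem 1.

### 6.5 Removing the additive error

Suppose values are multiples of $1/K$ and the equilibrium is exact. Put $\eta=1/(100nmK)$ and $\delta=10^{-11}\eta^2$. If $\mathrm{OPT}\ge\eta^2$, the second statement follows from the first.

Suppose $\mathrm{OPT}<\eta^2$. Main utilities are nonnegative, so main revenue is below $\eta^2$. The probability of any early bid of at least $\eta$ is therefore at most $\eta$. Each bidder's expected total surcharge over all items is at most $n\,\mathrm{OPT}+O^*(\sqrt\tau)\le\eta$.

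A type with $v_i([m])\ge1/K$ can bid a grid number in $[\eta,2\eta]$ on every item and submit the empty sharing lottery. She wins everything with probability at least $1-c-\eta$ and pays at most $3mη$ in expectation. Her main utility is thus at least $0.9\,v_i([m])$. All other types have value zero. Since every type best-responds, main-auction welfare is at least $0.9\,\mathrm{OPT}$, and $W\ge0.8\,\mathrm{OPT}$. ∎

## 7. Proof of Theorem 4

Here a payment between bidders forces a mixed strategy to reveal an entire valuation. Put $a=\delta/(3n)$ and $\omega=a2^{-m}$. Fix an injective map $b$ from allocations to $[0,1/K)$.

**Bids.** Each bidder $i\ge2$ names a bundle $T_i$ and a multiple $t_i\in[0,1]$ of $1/K$. Bidder 1 names guesses $T_i'$ for $i\ge2$ and an allocation $X$. Bidder 2 also names a bundle $Y$. Every bidder names a claim $S_i$.

**Payments.**

- Bidder $i\ge2$ pays $a$ to bidder 1 if $T_i=T_i'$.
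- The seller pays bidder 1 the amount $\omega\sum_{i\ge2}t_i\mathbf 1[T_i=X_i]+\omega2^{-m}b(X)$.
- The seller pays bidder 2 the amount $\omega$ if $Y=X_1$.
- Bidder $i\ge2$ is fined 2 if $S_i\not\subseteq X_i$. Bidder 1 is fined 2 if $S_1\not\subseteq Y$.

**Allocation.** Exactly one of the following events occurs.

- For each $i\ge2$, with probability $\omega$: bidder $i$ pays $t_i^2/2$ and receives $T_i$ with probability $t_i$.
- With probability $\omega2^{-m}$: bidder 1 receives $X_1$.
- Otherwise: each item claimed by exactly one bidder goes to her.

Fix an exact equilibrium. We determine its components in order.

*Reports are true.* The number $t_i$ affects bidder $i$ only through her test, so $t_i=v_i(T_i)$ almost surely. The test then contributes between $0$ and $\omega/2$ to her utility.

*Each $T_i$ is uniform.* Bidder 1 guesses only most likely values of $T_i$. Suppose some bundle is never guessed. Every guessed bundle $T$ is used by bidder $i$, who could switch to the unguessed bundle. Hence $a\Pr[T_i'=T]\le\omega/2$. Summing over $T$ gives $a\le2^m\omega/2=a/2$, a contradiction. So every bundle is guessed, and all bundles are equally likely.

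*The allocation $X$ is deterministic and optimal.* The part of bidder 1's utility that depends on $X$ is now
$$\omega2^{-m}\Big(\sum_iv_i(X_i)+b(X)\Big).$$
It has a unique maximizer, which maximizes welfare. Consequently $Y=X_1$ almost surely.

*The claims realize its welfare.* A fined claim is strictly worse than the empty claim, so $S_i\subseteq X_i$ for all $i$. Each bidder can therefore obtain all of $X_i$ by claiming it, which forces $v_i(S_i)=v_i(X_i)$. Claims are executed with probability at least $1-n\omega\ge1-\delta$. ∎

Paying every bidder a constant $a$ makes participation voluntary, at a total cost to the seller of at most $\delta$. Alternatively, a constant entry fee makes all payments nonnegative. Neither change affects the equilibria. The incentives in this last auction are exponentially small, which is why it is consistent with Roughgarden's theorem for approximate equilibria.
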